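\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\bh}{\mathbf h}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bG}{\mathbf G}
\newcommand{\e}{\mathrm e}
\DeclareMathOperator{\inv}{inv}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Prime values of polynomials and linear forms]{Rational points and prime values of polynomials\\ together with arbitrarily many linear forms}
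\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Bateman--Horn conjecture for a polynomial of degree $d$ taken together with any number of linear polynomials with pairwise non-proportional linear parts. The only assumption is that the singular locus of its top degree part has codimension at least $d^{5\log_2d}$, however many linear polynomials there are. In particular, all the variables may be required to be prime. The theorem of Destagnol and Sofos needs exponentially many variables and allows no further prime conditions. We also treat several non-linear polynomials, and deduce that the Brauer--Manin obstruction controls weak approximation for the associated cyclic norm equations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Norm equations and rational points}
Let $f_1,\dots,f_r\in\Z[x_1,\dots,x_n]$, and write $d_j$ for the degree of $f_j$ and $F_j$ for its top degree part. Suppose that $r=R+m$ with $R\ge1$ and $m\ge0$, that $2\le d_j\le d$ for $j\le R$, and that $d_j=1$ for $j>R$. Let $\sigma$ be the dimension of the variety in $\CC^n$ on which $\nabla F_1,\dots,\nabla F_R$ are linearly dependent, and put
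\begin{equation}\label{eq:n0}
k=4+\left\lfloor\log_2\left(R\binom{d+3}{5}\right)\right\rfloor,
\qquad n_0(d,R)=R\binom{d+k-1}{k}.
\end{equation}
We call $(f_1,\dots,f_r)$ \emph{admissible} if the linear forms $F_{R+1},\dots,F_r$ are pairwise non-proportional and
\begin{equation}\label{eq:hyp}
n-\sigma>n_0(d,R).
\end{equation}
The linear polynomials do not enter into \eqref{eq:hyp}, so $m$ may be far larger than $n$. For $d=2,3,4,5$ one has $n_0(d,1)=5,28,165,715$. In general, the inequality $\binom{d+3}5\le d^5/32$ gives
\[
n_0(d,1)\le d^k<d^{5\log_2d}.
\]

Let $K_1,\dots,K_l$ be cyclic extensions of $\Q$, let $b_i\in\Q^\times$, and let $e_{ij}\ge0$ be integers. Writing $\mathbf N_{K_i/\Q}$ for a norm form of $K_i$, consider the smooth variety
\begin{equation}\label{eq:X}
X:\quad \mathbf N_{K_i/\Q}(\y_i)=b_i\prod_{j=1}^rf_j(\x)^{e_{ij}}\quad(1\le i\le l),
\qquad f_1(\x)\cdots f_r(\x)\ne0.
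\end{equation}
Our first result confirms Colliot-Th\'el\`ene's conjecture on the Brauer--Manin obstruction for these varieties.

\begin{theorem}\label{thm:points}
Let $(f_1,\dots,f_r)$ be an admissible tuple of forms and let $V$ be a smooth compactification of $X$. Then $V(\Q)$ is dense in $V(\mathbf A_\Q)^{\operatorname{Br}}$. If every equation in \eqref{eq:X} has the shape $\mathbf N_{K_i/\Q}(\y_i)=b_if_{j(i)}(\x)$, then $X$ satisfies the Hasse principle and weak approximation.
\end{theorem}

Destagnol and Sofos \cite[Th.~1.1]{DS} proved the second assertion for a single form, under the condition
\begin{equation}\label{eq:DS}
n-\sigma\ge\max\{4,(d-1)2^{d-1}+1\}.
\end{equation}
The case in which every $f_j$ is linear is due to Harpaz, Skorobogatov and Wittenberg \cite{HSW}. Theorem~\ref{thm:points} allows both kinds of factor at once. We deduce it from a result on primes by the method of those papers.

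\subsection{Simultaneous prime values of polynomials}
For a box $\mathcal X\subset\R^n$, let $\pi_{\mathbf f}(\mathcal X)$ be the number of $\x\in\Z^n\cap\mathcal X$ for which $f_1(\x),\dots,f_r(\x)$ are all positive primes. Put
\[
\mathfrak S=\prod_p\frac{1-p^{-n}\#\{\x\in\F_p^n:f_1(\x)\cdots f_r(\x)=0\}}{(1-1/p)^r}.
\]
The following is our main theorem. It establishes the multivariable Bateman--Horn conjecture, as formulated in \cite[App.~A]{DS}, for all admissible tuples.

\begin{theorem}\label{thm:main}
Let $(f_1,\dots,f_r)$ be admissible, and let $\mathcal B\subset\R^n$ be a compact box on which $F_1,\dots,F_r$ are positive. Then $\mathfrak S$ converges absolutely, and for every $A>0$ and all large $P$ we have
\[
\pi_{\mathbf f}(P\mathcal B)=\mathfrak S\int_{P\mathcal B}\frac{\mathrm d\x}{\prod_{j=1}^r\log F_j(\x)}
+O_{A,\mathcal B,\mathbf f}\left(\frac{P^n}{(\log P)^A}\right).
\]
\end{theorem}

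The case $R=1$, $m=0$ was obtained under \eqref{eq:DS} in \cite[Th.~1.3]{DS}, using the estimates of Birch \cite{Birch}. General arithmetic functions and systems of polynomials have since been studied in \cite{DS2,DLS}, again with exponentially many variables. The refinements of Birch's theorem by Browning--Prendiville \cite{BP} and Diao--Wurzinger \cite{DW} also retain the exponential growth.

Linear polynomials on their own are covered by the work of Green, Tao and Ziegler \cite{GT,GTZ}, and the error term above is then due to Leng \cite{Leng}. Achenjang and Woo \cite{AW} have recently adjoined to the linear forms one binary quadratic form attached to an imaginary quadratic field. We know of no earlier asymptotic in which a general polynomial of higher degree is adjoined to arbitrarily many linear ones.

Taking $x_1,\dots,x_n$ as the linear polynomials gives prime values at prime arguments.

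\begin{corollary}\label{cor:primes}
Let $f\in\Z[x_1,\dots,x_n]$ have degree $d\ge2$ and satisfy $n-\sigma>n_0(d,1)$. Suppose that its top degree part is positive somewhere on $(0,\infty)^n$, and that for no prime $p$ does $f$ vanish on all of $(\F_p^\times)^n$. Then the tuples of primes $(p_1,\dots,p_n)$ for which $f(p_1,\dots,p_n)$ is prime are Zariski dense in $\mathbb A^n$.
\end{corollary}

\begin{proof}
Here $\mathfrak S>0$, so Theorem~\ref{thm:main} produces $\gg P^n(\log P)^{-n-1}$ such tuples of size $O(P)$. A fixed hypersurface contains only $O(P^{n-1})$ of them.
\end{proof}

For example, $29$ variables suffice for a non-singular cubic form and $166$ for a non-singular quartic form. Prime arguments in general forms have mostly been studied for the different problem of solving $F(\x)=0$, beginning with Cook and Magyar \cite{CM}. There Diao and Yamagishi \cite{DY} need $n\ge24d^42^d$ for non-singular forms of degree $d\ge4$.

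Two limitations should be pointed out. When $R=1$ and $m=0$, condition \eqref{eq:hyp} improves on \eqref{eq:DS} only for large $d$. Also, one would like $n_0(d,1)$ to be polynomial in $d$, and we do not prove this.

\subsection{Bounded functions evaluated at polynomials}
For a finitely supported $\phi:\Z\to\R$, an integer $s\ge2$ and $N\ge1$, define the Gowers norm at scale $N$ by
\[
\|\phi\|_{s,N}^{2^s}=N^{-s-1}\sum_{y\in\Z}\sum_{\ba\in\Z^s}\prod_{\omega\in\{0,1\}^s}\phi(y+\omega\cdot\ba).
\]
Theorem~\ref{thm:main} rests on a non-linear analogue of the generalised von Neumann theorem of \cite{GT}.

\begin{theorem}\label{thm:vN}
Let $(f_1,\dots,f_r)$ be admissible, let $s=2^{m+1}$ and let $A,C_0\ge1$. There exists $B>0$ with the following property. Let $\phi_j:\Z\to[-1,1]$ be supported on $|y|\le C_0P^{d_j}$ for $1\le j\le r$, and suppose that
$\|\phi_j\|_{s,P^{d_j}}\le(\log P)^{-B}$
for at least one $j$. Then
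\[
\sum_{\x\in\Z^n\cap\mathcal X}\ \prod_{j=1}^r\phi_j(f_j(\x))\ll\frac{P^n}{(\log P)^A},
\]
uniformly in the $\phi_j$ and in boxes $\mathcal X\subset[-C_0P,C_0P]^n$.
\end{theorem}

The proof does not use Weyl differencing. Every linear form vanishes along some direction of a fixed plane, so any number of linear factors can be removed by applying the Cauchy--Schwarz inequality inside that plane. It then suffices to show that the coefficients of the polynomials $f_i(\x+t_1\bv_1+t_2\bv_2)$ seldom fall into a prescribed sparse set (Proposition~\ref{prop:sparse}). We deduce this from a lower bound for the number of values taken by such coefficients (Proposition~\ref{prop:values}). That bound is proved by an induction in which each additional direction halves the loss in the exponent, which explains the logarithm in \eqref{eq:n0}.

Several ingredients have precedents. Restriction to general linear subspaces was studied by Harris, Mazur and Pandharipande \cite{HMP}. Shifts by multiples of a large prime occur in Heath-Brown's $q$-analogue of van der Corput's method \cite{HB}, and the halving is reminiscent of Bourgain's treatment of $(n,k)$-Besicovitch sets \cite{Bourgain}. Averages over the coefficients of a polynomial are the subject of Browning--Sofos--Ter\"av\"ainen \cite{BST}. The last step of \S\ref{s:end} is an elementary instance of concatenation in the sense of Tao and Ziegler \cite{TZ}.

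\begin{notation}
We write $|\cdot|$ for the supremum norm, $\|\alpha\|$ for the distance from $\alpha$ to $\Z$, $\tau$ for the divisor function, $\E$ for an average, and $\e(z)=\exp(2\pi iz)$. The parameter $P$ is large. Implied constants may depend on the polynomials and on all other quantities that are fixed as $P\to\infty$. The one in Theorem~\ref{thm:main} is ineffective, because of Siegel's theorem.
\end{notation}

\section{The proof of Theorem~\ref{thm:points}}

In this section we assume Theorem~\ref{thm:main}. Fix a generator of each $\operatorname{Gal}(K_i/\Q)$ and let $(K_i,a)$ denote the class of the corresponding cyclic algebra. Let $S_0$ be the finite set consisting of the real place, the primes that ramify in some $K_i$, the primes at which some $b_i$ is not a unit, and the primes $p$ for which $f_1\cdots f_r$ vanishes on all of $\F_p^n$.

\subsection{A preliminary lemma}

\begin{lemma}\label{lem:approx}
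Let $S\supset S_0$ be finite. Suppose that points $(\x_v,\y_v)\in X(\Q_v)$, for $v\in S$, satisfy
\begin{equation}\label{eq:inv}
\sum_{v\in S}\inv_v(K_i,f_j(\x_v))=0\qquad\text{whenever }e_{ij}\ne0.
\end{equation}
Then they can be approximated simultaneously by a point of $X(\Q)$.
\end{lemma}

\begin{proof}
Let $E=\prod_i[K_i:\Q]$. For $\rho\in\Q^\times$, the dilation $\x\mapsto\rho^E\x$ lifts to an automorphism of $X$ and does not change the classes $(K_i,f_j(\x))$. We may therefore assume that $\x_p\in\Z_p^n$ for all primes $p\in S$.

Let $c_j=\pm\prod_{p\in S}p^{v_p(f_j(\x_p))}$ have the sign of $f_j(\x_\infty)$. Choose $\ba\in\Z^n$ very close to $\x_p$ for each prime $p\in S$, and let $W$ be a high power of $\prod_{p\in S}p$. The polynomials
\[
g_j(\mathbf z)=c_j^{-1}f_j(\ba+W\mathbf z)
\]
have integer coefficients and form an admissible tuple. Their top degree parts are positive on a small box $\mathcal B$ centred at $\x_\infty$. Modulo a prime in $S$ they are non-zero constants, and modulo any other prime $p$ their product does not vanish on all of $\F_p^n$. Hence their singular series is positive.

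Apply Theorem~\ref{thm:main} with $P=\rho^E/W$, where $\rho\equiv1\pmod W$ is a large integer. We obtain $\x=\ba+W\mathbf z$ with $\mathbf z\in P\mathcal B$ and $f_j(\x)=c_jp_j$ for primes $p_j\notin S$. The point $\x'=\rho^{-E}\x$ is close to $\x_v$ for every $v\in S$.

Suppose that $e_{ij}\neq0$. The class $(K_i,f_j(\x'))=(K_i,c_jp_j)$ has invariant zero outside $S\cup\{p_j\}$. By continuity and \eqref{eq:inv}, its invariants in $S$ sum to zero. By the reciprocity law, its invariant at $p_j$ also vanishes. Thus the fibre of $X\to\mathbb A^n$ above $\x'$ has a $\Q_v$-point for every $v\notin S$. For $v\in S$ it has one close to $(\x_v,\y_v)$, since this morphism is smooth. The fibre is a product of torsors under norm one tori of cyclic extensions. These satisfy the Hasse principle and weak approximation, and the lemma follows.
\end{proof}

\subsection{Conclusion of the proof}
If the equations have the special shape in the theorem, then
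$\inv_v(K_i,f_{j(i)}(\x_v))=-\inv_v(K_i,b_i)$
at every local point. So \eqref{eq:inv} holds for every $S\supset S_0$ by reciprocity, and the second assertion follows from Lemma~\ref{lem:approx}.

For the first assertion, take a point of $V(\mathbf A_\Q)^{\operatorname{Br}}$ and a finite set $S\supset S_0$. Since $X$ is geometrically rational, $\operatorname{Br}V$ is finite modulo constants, so a small deformation puts the local points in $X$. We apply Harari's formal lemma \cite[Cor.~2.6.1]{Harari} to the finitely many classes $(K_i,f_j)\in\operatorname{Br}X$. It states that we can enlarge $S$, and choose local points of $X$ at the new places, so that \eqref{eq:inv} holds. Lemma~\ref{lem:approx} completes the proof.\qed

\section{The proof of Theorem~\ref{thm:main}}

In this section we assume Theorem~\ref{thm:vN}.

\subsection{Auxiliary estimates}
For $N\ge3$ define the Cram\'er model
\[
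\Lambda_N(y)=\prod_{p<z(N)}\frac p{p-1}\mathbf 1_{p\nmid y},\qquad z(N)=\exp\big((\log N)^{1/10}\big).
\]

\begin{lemma}[Leng]\label{lem:Leng}
For all $s\ge2$ and $B>0$, the von Mangoldt function satisfies
\[
\|(\Lambda-\Lambda_N)\mathbf 1_{[1,N]}\|_{s,N}\ll_{s,B}(\log N)^{-B}.
\]
\end{lemma}

This is the Gowers norm estimate of \cite[\S5]{Leng}, which relies on the inverse theorem of Leng, Sah and Sawhney \cite{LSS}. The correction for a possible exceptional zero has been removed by means of \cite[\S2]{TT} and Siegel's theorem. See also \cite[\S4]{MTW}. Proper prime powers contribute a negative power of $N$ to the norm, so we may replace $\Lambda$ by the function $\vartheta$ that equals $\log y$ at primes and $0$ elsewhere.

\begin{lemma}\label{lem:local}
For $T\subset\{1,\dots,r\}$, the proportion of $\x\in\F_p^n$ at which $\prod_{j\in T}f_j$ vanishes is $\#T/p+O(p^{-3/2})$. In particular, $\mathfrak S$ converges absolutely.
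\end{lemma}

\begin{proof}
A reducible form is singular in codimension at most $2$. Hence admissibility implies that the $F_j$, and therefore the $f_j$, are absolutely irreducible and pairwise non-proportional. The claim follows from the Lang--Weil estimate.
\end{proof}

\subsection{Conclusion of the proof}
Choose a constant $C$ such that $1\le f_j\le N_j=CP^{d_j}$ on $P\mathcal B$, and let $\mathcal X\subset P\mathcal B$ be any box. The functions $\vartheta$ and $\Lambda_{N_j}$ are $O(\log P)$ on $[1,N_j]$. Replacing one factor at a time, Theorem~\ref{thm:vN} and Lemma~\ref{lem:Leng} give
\begin{equation}\label{eq:model}
\sum_{\x\in\Z^n\cap\mathcal X}\prod_j\vartheta(f_j(\x))
=\sum_{\x\in\Z^n\cap\mathcal X}\prod_j\Lambda_{N_j}(f_j(\x))+O\big(P^n(\log P)^{-A'}\big)
\end{equation}
for every $A'>0$.

Let $T_p=\{j:p<z(N_j)\}$, and let $\varrho_p$ be the proportion in Lemma~\ref{lem:local} for $T=T_p$. If some $\varrho_p$ equals $1$, then the sum on the right and $\mathfrak S$ both vanish. Otherwise we have a sieve problem of bounded dimension, whose remainder for a square-free modulus $q\le P$ is $O(qP^{n-1})$. The fundamental lemma \cite[Ch.~6]{FI}, with level $P^{1/4}$, evaluates the sum on the right of \eqref{eq:model} as
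\[
\operatorname{vol}(\mathcal X)\prod_p(1-\varrho_p)(1-1/p)^{-\#T_p}+O\big(P^n(\log P)^{-A'}\big).
\]
The factors with $p<\min_jz(N_j)$ are those of $\mathfrak S$, and all factors of both products are $1+O(p^{-3/2})$. So in either case the left side of \eqref{eq:model} equals
$\mathfrak S\operatorname{vol}(\mathcal X)+O(P^n(\log P)^{-A'})$.

Finally, cut $P\mathcal B$ into $O((\log P)^{nA})$ boxes of side $O(P(\log P)^{-A})$. For $\x,\x'$ in the same box we have $\log f_j(\x)=\log F_j(\x')+O((\log P)^{-A})$. Take $A'=(n+1)A$, divide by the logarithms on each box, and sum over the boxes. This proves Theorem~\ref{thm:main}.\qed

\section{The proof of Theorem~\ref{thm:vN}}

\subsection{First steps}
We may suppose that $P$ is an integer. We may also suppose that $m\ge2$, by adjoining linear polynomials for which $\phi_j$ equals $1$ throughout the relevant range. Put $M=m-1$ and note that $2^M\le s$.

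We single out one linear polynomial, choosing the one for which $\phi_j$ has small norm if there is such a linear polynomial. We rename it $f_0$, with associated $F_0$, $\phi_0$ and $d_0=1$. The other linear polynomials will be called $\ell_1,\dots,\ell_M$. One of $\phi_0,\dots,\phi_R$ now has small norm.

Given $\bv_1,\dots,\bv_k\in\Z^n$, $0\le i\le R$ and $j\le k$, write
\[
f_i(\x+t_1\bv_1+\dots+t_j\bv_j)=\sum_{\beta\in\Z_{\ge0}^j}f_{i,\beta}(\x)\bt^\beta,
\]
and define $F_{i,\beta}$ likewise. For $\iota=(i,\beta)$ put $d_\iota=d_i-\beta_1-\dots-\beta_j$. Then $f_\iota$ has integer coefficients and degree at most $d_\iota$, and its part of degree $d_\iota$ is $F_\iota$. Let
\[
I_j=\{\iota:d_\iota\ge1\},\qquad \bG_j(\x)=(f_\iota(\x))_{\iota\in I_j},\qquad D_j=\sum_{\iota\in I_j}d_\iota.
\]
We identify $I_{j+1}$ with the set of pairs $(\iota,l)$ with $\iota\in I_j$ and $0\le l<d_\iota$. Thus
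\begin{equation}\label{eq:shift}
f_\iota(\x+t\bv_{j+1})=\sum_{0\le l<d_\iota}f_{\iota,l}(\x)t^l+\gamma_\iota t^{d_\iota}
\end{equation}
for certain integers $\gamma_\iota$. By \eqref{eq:n0} and \eqref{eq:hyp} we have
\begin{equation}\label{eq:sizes}
\#I_3<\#I_k\le n_0(d,R)+1\le n-\sigma.
\end{equation}

We shall twice use a standard fact: the common zero set of some polynomials of degree at most $e$ has dimension no larger than the common zero set of their parts of degree $e$.

\begin{lemma}\label{lem:generic}
For $(\bv_1,\dots,\bv_k)$ in a non-empty Zariski open set, the following hold.
\begin{enumerate}
\item The Jacobian matrix of $\bG_k$ has a maximal minor that is not identically zero.
\item The maximal minors of the Jacobian matrix of $\bG_3$ vanish simultaneously only in codimension at least $2$, and one of them has degree exactly $\Delta=D_3-\#I_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
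Let $Z_j\subset(\CC^n)^{j+1}$ be the set of $(\x,\bv_1,\dots,\bv_j)$ at which the vectors $\nabla F_\iota(\x)$, $\iota\in I_j$, are linearly dependent. We claim that
\begin{equation}\label{eq:codim}
\operatorname{codim}Z_j\ge n-\sigma+1-\#I_j.
\end{equation}
These vectors are the coefficients of the forms $(\nabla F_i)(t_0\x+t_1\bv_1+\dots+t_j\bv_j)$ in $t_0,\dots,t_j$, and $\nabla F_0$ is a non-zero constant. So $Z_j$ is the union of the varieties
\[
Z(\lambda):\quad\sum_{i=1}^R\lambda_i\big((\nabla F_i)(t_0\x+t_1\bv_1+\dots+t_j\bv_j)\big)\in\CC\,\nabla F_0.
\]
Here $\lambda_i$ is a linear functional on forms of degree $d_i-1$, and $\lambda=(\lambda_1,\dots,\lambda_R)$ runs over a projective space of dimension $\#I_j-2$. It is enough to show that $\operatorname{codim}Z(\lambda)\ge n-\sigma-1$.

By passing to top degree parts, we may assume that all $i$ with $\lambda_i\ne0$ have the same value $e$ of $d_i-1$. Then $Z(\lambda)$ is a cone, and a linear change of $t_0,\dots,t_j$ does not alter its dimension. Powers of linear forms span the forms of degree $e$, so we may assume that the numbers $a_i=\lambda_i(t_0^{d_i-1})$ are not all zero. Put
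\[
\lambda_i^\varepsilon(g)=\lambda_i\big(g(t_0,\varepsilon t_1,\dots,\varepsilon t_j)\big).
\]
The cones $Z(\lambda^\varepsilon)$ with $\varepsilon\ne0$ are isomorphic to $Z(\lambda)$. Hence $\dim Z(\lambda)\le\dim Z(\lambda^0)$, by upper semicontinuity of dimension in a projective family. Now $Z(\lambda^0)$ is defined by $\sum a_i\nabla F_i(\x)\in\CC\nabla F_0$. One more homogeneous equation cuts this down to $\sum a_i\nabla F_i(\x)=\mathbf 0$, which has codimension at least $n-\sigma$. This proves \eqref{eq:codim}.

By \eqref{eq:sizes}, the codimensions of $Z_k$ and $Z_3$ are at least $1$ and $2$ respectively. The same is true of their fibres over a general $(\bv_1,\dots,\bv_k)$. Finally, a maximal minor for $\bG_j$ has degree at most $D_j-\#I_j$, and its part of that degree is the corresponding minor for $(F_\iota)_{\iota\in I_j}$. Both assertions follow.
\end{proof}

We fix $\bv_1,\dots,\bv_k\in\Z^n$ as in Lemma~\ref{lem:generic}. We also require that the linear parts of $f_0,\ell_1,\dots,\ell_M$ be non-zero and pairwise non-proportional on the plane spanned by $\bv_1,\bv_2$. This is another non-empty open condition.

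\subsection{The number of values on a dense set}
Call $\mathcal E\subset\Z^n$ \emph{dense} if $\mathcal E\subset[-CP,CP]^n$ and $\#\mathcal E\ge P^n(\log P)^{-C}$ for a constant $C$. The estimates of this subsection are uniform in $\mathcal E$ for each fixed $C$, and $C$ may be enlarged a bounded number of times.

\begin{proposition}\label{prop:values}
There is $\eta>0$ such that $\#\bG_3(\mathcal E)\ge P^{D_3-1+\eta}$ for every dense set $\mathcal E$, once $P$ is large in terms of $C$.
\end{proposition}

Fix a small $\varepsilon>0$ and take a prime $p$ with $P^{1-\varepsilon}\le p\le2P^{1-\varepsilon}$. A \emph{profile} on $I_j$ is a tuple of integers $a=(a_\iota)$ with $0\le a_\iota\le d_\iota$. To a profile we attach the map
\[
\Pi_a(\x)=\big(f_\iota(\x)\bmod p^{a_\iota}\big)_{\iota\in I_j}.
\]

\begin{lemma}\label{lem:halving}
Let $3\le j\le k$. For every profile $a$ on $I_j$ and every dense set $\mathcal E$ we have, as $P\to\infty$,
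\[
\log_p\#\Pi_a(\mathcal E)\ge\sum_{\iota\in I_j}a_\iota-2^{j-k}\sum_{\iota\in I_j}\binom{a_\iota}2-o(1).
\]
\end{lemma}

\begin{proof}
We use downward induction on $j$. Let $j=k$, and let $u$ be the number of non-zero $a_\iota$. Discard the $O(P^n/p)$ points of $\mathcal E$ at which $p$ divides the minor in Lemma~\ref{lem:generic}(1). At the other points, the reductions modulo $p$ of the $u$ relevant polynomials have independent gradients. By B\'ezout's theorem, each value of $\Pi_a$ therefore arises from $O(p^{n-u})$ residue classes modulo $p$, and hence from $O(P^np^{-u})$ points. Thus $\#\Pi_a(\mathcal E)\ge p^{u-o(1)}$. This suffices, since $a_\iota-\binom{a_\iota}2\le1$.

Now let $j<k$ and assume the lemma for $j+1$. For $0\le i\le d$ put
\[
a^{(i)}_\iota=\min\{a_\iota,i\},\qquad \mathcal A_i=\Pi_{a^{(i)}}(\mathcal E),\qquad m_i=\#\{\iota:a_\iota>i\}.
\]
Reduction maps $\mathcal A_{i+1}$ onto $\mathcal A_i$, and $\mathcal A_0$ is a single point.

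We first make these maps regular. For $i=d-1,\dots,0$ in turn, sort the elements of $\mathcal A_i$ dyadically by their number of lifts to $\mathcal A_{i+1}$. Keep the class that accounts for the most points of $\mathcal E$, and discard all other points. This does not disturb the numbers of lifts at the levels already treated. So, after replacing $\mathcal E$ by a dense subset, every element of $\mathcal A_i$ has between $p^{m_i-\delta_i}$ and $2p^{m_i-\delta_i}$ lifts, for some real $\delta_i$. Since $\sum m_i=\sum a_\iota$ and $\sum im_i=\sum\binom{a_\iota}2$, it remains to prove that
\begin{equation}\label{eq:goal}
\sum_{0\le i<d}\big(\delta_i-2^{j-k}im_i\big)\le o(1).
\end{equation}

Write $\bv=\bv_{j+1}$, let $H$ be the integer part of a large fixed power of $\log P$, and let
\[
\nu(\x)=\#\{1\le h\le H:\x+ph\bv\in\mathcal E\}.
\]
This function is at most $H$, is supported on $|\x|\ll P$, and has sum $H\#\mathcal E$. The points with $\nu(\x)<d$ contribute $O(P^n)$, which is less than half of this sum. So $\nu(\x)\ge d$ for at least $\#\mathcal E/2$ points. By the pigeonhole principle there are distinct $h_0,\dots,h_{d-1}\in[1,H]$ for which
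\[
\mathcal E'=\{\x:\x+ph_u\bv\in\mathcal E\text{ for }0\le u<d\}
\]
is dense. The differences of the $h_u$ are units modulo $p$.

Fix $1\le w\le d$ and define a profile on $I_{j+1}$ by $b_{\iota,l}=\max\{a_\iota^{(w)}-l,0\}$. For $\x\in\mathcal E'$ consider
\[
Y_u=\Pi_{a^{(w)}}(\x+ph_u\bv)\in\mathcal A_w\qquad(0\le u<w).
\]
By \eqref{eq:shift}, the coefficient of $h^l$ in $f_\iota(\x+ph\bv)$ is divisible by $p^l$, and equals $p^lf_{\iota,l}(\x)$ for $l<d_\iota$. Modulo $p^u$ this is therefore a polynomial in $h$ of degree less than $u$. Lagrange interpolation has two consequences.
\begin{enumerate}
\item The values $Y_0,\dots,Y_{w-1}$ determine $\Pi_b(\x)$.
\item For $u<w$, the values $Y_0,\dots,Y_{u-1}$ determine the image of $Y_u$ in $\mathcal A_u$.
\end{enumerate}
By (2), once the earlier values are known there are $O(\prod_{u\le i<w}p^{m_i-\delta_i})$ possibilities for $Y_u$. By (1), it follows that
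\[
\log_p\#\Pi_b(\mathcal E')\le\sum_{i<w}(i+1)(m_i-\delta_i)+o(1).
\]
On the other hand,
\[
\sum b_{\iota,l}=\sum_{i<w}(i+1)m_i,\qquad\sum\binom{b_{\iota,l}}2=\frac12\sum_{i<w}(i+1)im_i.
\]
The induction hypothesis, applied to $b$ and $\mathcal E'$, now yields
\[
T_w:=\sum_{i<w}(i+1)\big(\delta_i-2^{j-k}im_i\big)\le o(1)\qquad(1\le w\le d).
\]
By partial summation, the left side of \eqref{eq:goal} equals
\[
\frac{T_d}d+\sum_{w=1}^{d-1}\frac{T_w}{w(w+1)}\le o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:values}]
Take $j=3$ and $a_\iota=d_\iota$ in Lemma~\ref{lem:halving}. By the choice of $k$,
\[
\sum_{\iota\in I_3}\binom{d_\iota}2=\sum_{i=1}^R\binom{d_i+3}5<2^{k-3}.
\]
Hence $\#\bG_3(\mathcal E)\ge p^{D_3-\theta-o(1)}$ for some $\theta<1$ independent of $\varepsilon$. It suffices to take $\varepsilon$ small.
\end{proof}

\subsection{Regular points}
Put $\mu=\#I_3$. Let $g(\x)$ be the greatest common divisor of the maximal minors of the Jacobian matrix of $\bG_3$ at $\x$. Let $J$ be one such minor of degree $\Delta=D_3-\mu\ge1$. Let $C_1=C_0+|\bv_3|$, and let $L$ be a fixed positive power of $\log P$.

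We call an integer point with $|\x|\le C_1P$ \emph{regular} if $|J(\x)|\ge P^\Delta/L$ and $g(\x)$ has no divisor in $(L,P]$. The exponents in the next two lemmas do not depend on the choice of $L$.

\begin{lemma}\label{lem:irregular}
For some $c>0$, all but $O(P^nL^{-c})$ integer points with $|\x|\le C_1P$ are regular.
\end{lemma}

\begin{proof}
After a unimodular change of variables, $J$ contains the monomial $x_1^\Delta$. Wherever $J$ is small, $x_1$ must be close to one of the $\Delta$ roots determined by the other variables. Over $\R$, this shows that $|J(\x)|<P^\Delta/L$ for only $O(P^nL^{-1/\Delta})$ points. Over $\Q_p$, it shows that $p^j\mid J(\x)$ for a proportion $O(p^{-j/\Delta})$ of all $\x$, uniformly in the prime $p$ and in $j$.

Let $\varrho(q)$ be the proportion of $\x\bmod q$ with $q\mid g(\x)$. This function is multiplicative, and Lemma~\ref{lem:generic}(2) gives $\varrho(p)\ll p^{-2}$. Therefore
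\[
\varrho(p^j)\ll\min\{p^{-2},p^{-j/\Delta}\}\le p^{-3/2-j/(4\Delta)},
\]
and $\sum_q\varrho(q)q^c$ converges for $c=1/(8\Delta)$. The number of points at which $g$ has a divisor in $(L,P]$ is thus $\ll P^n\sum_{q>L}\varrho(q)\ll P^nL^{-c}$.
\end{proof}

\begin{lemma}\label{lem:count}
For $1\le q\le P$ and $\bc\in\Z^{I_3}$, the number of regular $\x$ satisfying
\[
f_\kappa(\x)\equiv c_\kappa\pmod q,\qquad|f_\kappa(\x)-c_\kappa|\le qP^{d_\kappa-1}\qquad(\kappa\in I_3)
\]
is $\ll(L\tau(q))^{O(1)}P^{n-\mu}$.
\end{lemma}

\begin{proof}
Partition $\R^n$ into cubes of side $q$. We count separately the cubes and the residue classes modulo $q$ that contain a solution.

Consider the real region defined by
\[
|\x|\ll P,\qquad|J(\x)|\ge P^\Delta/(2L),\qquad|f_\kappa(\x)-c_\kappa|\ll qP^{d_\kappa-1}\quad(\kappa\in I_3).
\]
Fix the $n-\mu$ variables that do not index columns of $J$. By B\'ezout's theorem, $\bG_3$ is $O(1)$-to-one in the other variables wherever $J\ne0$. A change of variables bounds the volume of the region by $O(Lq^\mu P^{n-\mu})$. The region contains a ball of radius $\asymp q/L$ about each solution, because $|\nabla J|\ll P^{\Delta-1}$ and $|\nabla f_\kappa|\ll P^{d_\kappa-1}$. So $O(L^{n+1}(P/q)^{n-\mu})$ cubes contain a solution.

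For a regular point, $u=\gcd(g(\x),q)$ is at most $L$. Fix $u$, let $p\mid q$ be prime, and put $l=v_p(q)$ and $j=v_p(u)$. We claim that there are $O(p^{3j\mu+l(n-\mu)})$ possibilities for $\x\bmod p^l$. If $j=0$, this follows from B\'ezout's theorem and Hensel's lemma. If $l\le3j$, it is trivial.

In the remaining case some maximal minor has valuation exactly $j$. Fix such a minor, fix its $\mu$ variables modulo $p^{j+1}$, and fix the other variables modulo $p^l$. Suppose that two solutions differ by a vector of valuation $w<l$, so that $w\ge j+1$. Taylor's formula and Cramer's rule give $w+j\ge\min\{l,2w\}$, whence $w\ge l-j$. There are thus at most $p^{j\mu}$ solutions for each choice, and the claim follows because $2j+1\le3j$.

Multiplying over $p$ and summing over $u$, we find $\ll L^{3\mu+1}\tau(q)^{O(1)}q^{n-\mu}$ residue classes. A cube and a residue class determine $\x$, which completes the proof.
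\end{proof}

\subsection{Sparse sets of coefficients}
We now average along the direction $\bv_3$. This converts Proposition~\ref{prop:values}, which loses a power of $P$, into a statement that loses only logarithms.

\begin{proposition}\label{prop:sparse}
For every $A>0$ there is $B>0$ such that, if $\Phi:\Z^{I_2}\to[0,1]$ is finitely supported and $\sum_\y\Phi(\y)\le P^{D_2}(\log P)^{-B}$, then
\[
\sum_{|\x|\le C_0P}\Phi(\bG_2(\x))\ll P^n(\log P)^{-A}.
\]
\end{proposition}

\begin{proof}
For $\bc\in\Z^{I_3}$ define $\y(\bc,t)\in\Z^{I_2}$ and an averaging operator by
\[
y_\iota(\bc,t)=\sum_{l<d_\iota}c_{\iota,l}t^l+\gamma_\iota t^{d_\iota},\qquad
\mathcal M\Phi(\bc)=\frac1P\sum_{t=1}^P\Phi(\y(\bc,t)).
\]
By \eqref{eq:shift} we have $\bG_2(\x+t\bv_3)=\y(\bG_3(\x),t)$. Since $\Phi\ge0$, it follows that
\begin{equation}\label{eq:average}
\sum_{|\x|\le C_0P}\Phi(\bG_2(\x))\le\sum_{|\x|\le C_1P}\mathcal M\Phi(\bG_3(\x)).
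\end{equation}

Fix a real Schwartz function $w$, with $\widehat w$ supported in $[-1/4,1/4]$, such that
\[
W(\bc)=\prod_{\kappa\in I_3}w(c_\kappa/P^{d_\kappa})
\]
is at least $1$ at all points $\bG_3(\x)$ with $|\x|\le C_1P$. For $\alpha\in(\R/\Z)^{I_2}$, let $q(\alpha)$ be the least positive integer $q\le P$ such that
\[
\|q\alpha_\iota\|\le P^{1-d_\iota}\qquad(\iota\in I_2),
\]
and put $q(\alpha)=\infty$ if there is none. For $q\in\{1,\dots,P,\infty\}$ set
\[
\Phi_q(\y)=\int_{q(\alpha)=q}\widehat\Phi(\alpha)\e(\alpha\cdot\y)\,\mathrm d\alpha,
\qquad\Theta_q=W\cdot\mathcal M\Phi_q.
\]
Then $\sum_q\Theta_q=W\cdot\mathcal M\Phi$, and Parseval's identity gives
\begin{equation}\label{eq:parseval}
\sum_q\|\Phi_q\|_2^2=\|\Phi\|_2^2\le P^{D_2}(\log P)^{-B}.
\end{equation}

\emph{A mean square estimate.} We claim that
\begin{equation}\label{eq:L2}
\|\Theta_q\|_2^2\ll\frac{P^{D_3-D_2}}{\min\{q,P\}}\|\Phi_q\|_2^2.
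\end{equation}
Write $\bc=(\bc_0,\bc')$, where $\bc_0=(c_{\iota,0})_{\iota\in I_2}$, and let $W'(\bc')$ be the part of $W$ involving $\bc'$. Bound the other factors of $W$ by a constant and apply Parseval's identity in $\bc_0$. This gives
\[
\|\Theta_q\|_2^2\ll\int_{q(\alpha)=q}|\widehat\Phi(\alpha)|^2\sum_{\bc'}W'(\bc')^2
\bigg|\frac1P\sum_{t=1}^P\e\big(\alpha\cdot\y((\mathbf 0,\bc'),t)\big)\bigg|^2\mathrm d\alpha.
\]
Expand the square. For each pair $t,t'$ the sum over $\bc'$ is $O(P^{D_3-D_2})$. By Poisson summation in $c_{\iota,1}$, it vanishes unless
\[
\|(t-t')\alpha_\iota\|\le\tfrac12P^{1-d_\iota}
\]
whenever $d_\iota\ge2$. For $d_\iota=1$ this inequality holds trivially. Given $t'$, any two distinct values of $t$ satisfying these inequalities differ by at least $q(\alpha)$. So there are at most $1+P/q$ such values, and \eqref{eq:L2} follows.

\emph{The term $q=\infty$.} By \eqref{eq:parseval} and \eqref{eq:L2}, there are $O(P^{D_3-1}(\log P)^{2A})$ vectors $\bc$ with $|\Theta_\infty(\bc)|>(\log P)^{-A}$. By Proposition~\ref{prop:values}, they cannot contain the image of a dense set. Hence
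\begin{equation}\label{eq:minor}
|\Theta_\infty(\bG_3(\x))|\le(\log P)^{-A}
\end{equation}
for all but $O(P^n(\log P)^{-A})$ points with $|\x|\le C_1P$.

\emph{The terms $q\le P$.} The function $\Theta_q$ is a superposition of the functions
$W(\bc)\e(\sum_{\iota,l}\alpha_\iota t^lc_{\iota,l})$
with $q(\alpha)=q$ and $1\le t\le P$. Since $d_{(\iota,l)}=d_\iota-l$, its Fourier transform is supported on frequencies $\xi$ with
\[
\|q\xi_\kappa\|\le P^{1-d_\kappa}+\tfrac14qP^{-d_\kappa}\le2P^{1-d_\kappa}\qquad(\kappa\in I_3).
\]
Fix a Schwartz function $\rho$ such that $\widehat\rho$ equals $1$ on $[-2,2]$ and is supported in $[-3,3]$. Let $K_q$ be the function supported on $q\Z^{I_3}$ that is given by
\[
K_q(q\bu)=\prod_{d_\kappa\ge2}P^{1-d_\kappa}\rho\big(u_\kappa P^{1-d_\kappa}\big)\prod_{d_\kappa=1}\mathbf 1_{u_\kappa=0}.
\]
Poisson summation shows that $\widehat K_q=1$ at the frequencies above, so $\Theta_q=\Theta_q*K_q$. As $\|K_q\|_1\ll1$, we deduce that $|\Theta_q|^2\ll|\Theta_q|^2*|K_q|$. Lemma~\ref{lem:count} and the rapid decay of $\rho$ give
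\[
\sum_{\x\text{ regular}}|K_q(\bG_3(\x)-\bc)|\ll(L\tau(q))^{O(1)}P^{n-D_3},
\]
uniformly in $\bc$. Combining this with \eqref{eq:L2}, we obtain
\[
\sum_{\x\text{ regular}}|\Theta_q(\bG_3(\x))|^2\ll\frac{(L\tau(q))^{O(1)}}qP^{n-D_2}\|\Phi_q\|_2^2.
\]
Apply the Cauchy--Schwarz inequality in $\x$ and then in $q$, and use \eqref{eq:parseval}. Since $\sum_{q\le P}\tau(q)^{O(1)}/q\ll(\log P)^{O(1)}$, the result is
\begin{equation}\label{eq:major}
\sum_{q\le P}\ \sum_{\x\text{ regular}}|\Theta_q(\bG_3(\x))|\ll P^nL^{O(1)}(\log P)^{O(1)-B/2}.
\end{equation}

To finish, take $L=(\log P)^{A/c}$ with $c$ as in Lemma~\ref{lem:irregular}. In \eqref{eq:average} we use $\mathcal M\Phi\le1$ at the $O(P^n(\log P)^{-A})$ points that are irregular or violate \eqref{eq:minor}. At the other points we use $\mathcal M\Phi\le\sum_q|\Theta_q|$ together with \eqref{eq:minor} and \eqref{eq:major}. This proves the proposition when $B$ is large enough.
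\end{proof}

\subsection{Conclusion of the proof}\label{s:end}
We need the usual iterated form of the Cauchy--Schwarz inequality.

\begin{lemma}\label{lem:CS}
Let $\Psi,\psi_1,\dots,\psi_e$ be functions from an abelian group to $[-1,1]$, and let $U_1,\dots,U_e$ be non-empty finite subsets of the group. Suppose that, for each $j$, the function $\psi_j$ is invariant under translation by the elements of $U_j$ and $\#(\operatorname{supp}\Psi-U_j)\le Y$. Then
\[
\bigg|\frac1Y\sum_x\Psi(x)\prod_{j=1}^e\psi_j(x)\bigg|^{2^e}
\le\frac1Y\sum_x\ \E_{u_j^0,u_j^1\in U_j}\prod_{\omega\in\{0,1\}^e}\Psi\Big(x+\sum_ju_j^{\omega_j}\Big).
\]
\end{lemma}

\begin{proof}
Replace $x$ by $x+u_1$ and average over $u_1\in U_1$. The factor $\psi_1$ is unchanged, and the Cauchy--Schwarz inequality in $x$ removes it. For each $u_1^0,u_1^1$, what remains is a sum of the same kind, with $\Psi(x+u_1^0)\Psi(x+u_1^1)$ in place of $\Psi$. Induction and Jensen's inequality complete the proof.
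\end{proof}

Let $\phi:\Z\to[-1,1]$ be supported on $|y|\ll N$. For $\ba\in\Z^e$ put
\[
T_\phi(\ba)=\frac1N\sum_y\prod_{\omega\in\{0,1\}^e}\phi(y+\omega\cdot\ba).
\]
Then $T_\phi\ll1$ and $\sum_\ba T_\phi(\ba)^2=N^e\|\phi\|_{e+1,N}^{2^{e+1}}$. Hence every $\nu:\Z^e\to[0,1]$ satisfies
\begin{equation}\label{eq:T}
\sum_\ba\nu(\ba)|T_\phi(\ba)|\le\|\nu\|_2N^{e/2}\|\phi\|_{e+1,N}^{2^e}.
\end{equation}
Taking for $\nu$ the indicator function of the support of $T_\phi$ shows that $\|\phi\|_{e,N}\ll\|\phi\|_{e+1,N}$.

\subsubsection{Removing the linear factors}
Let $\Sigma$ be the sum in Theorem~\ref{thm:vN}. From now on $L$ denotes a large fixed power of $\log P$, to be chosen at the end, and $H=\lfloor P/L\rfloor$. Write $V\bt=t_1\bv_1+t_2\bv_2$. Choose non-zero $\theta_1,\dots,\theta_M\in\Z^2$ such that $\ell_j$ is invariant under translation by $V\theta_j$. By the choice of $\bv_1,\bv_2$, the $\theta_j$ are pairwise non-parallel and $F_0(V\theta_j)\ne0$.

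For $\bh=(h_j^0,h_j^1)_{j\le M}\in\{1,\dots,H\}^{2M}$ and $\omega\in\{0,1\}^M$, put $\bt_\omega=\sum_jh_j^{\omega_j}\theta_j$. To $\bc\in\Z^{I_2}$ we attach the polynomials
\[
g_i(\bt)=\sum_{\beta:\,(i,\beta)\in I_2}c_{i,\beta}\bt^\beta+F_i(V\bt)\qquad(0\le i\le R),
\]
so that $g_i(\bt)=f_i(\x+V\bt)$ when $\bc=\bG_2(\x)$. Fix $C_2$ such that $|f_\iota(\x)|\le C_2P^{d_\iota}$ for $|\x|\le C_0P$ and $\iota\in I_2$. Define
\[
\Phi(\bc)=\E_\bh\prod_{\omega\in\{0,1\}^M}\prod_{i=0}^R\phi_i(g_i(\bt_\omega))
\]
if $|c_\iota|\le C_2P^{d_\iota}$ for all $\iota=(i,\beta)$ with $\beta\ne\mathbf 0$, and put $\Phi(\bc)=0$ otherwise. The average over $h_1^0,h_1^1$ is a square, so $0\le\Phi\le1$. The supports of the $\phi_i$ force $c_{i,\mathbf 0}\ll P^{d_i}$, so $\Phi$ is finitely supported.

Apply Lemma~\ref{lem:CS} with $\Psi=\mathbf 1_{\mathcal X}\prod_{i=0}^R\phi_i\circ f_i$ and $U_j=\{hV\theta_j:1\le h\le H\}$. The shifted copies of $\mathbf 1_{\mathcal X}$ agree with $\mathbf 1_{\mathcal X}$ outside a set of $O(HP^{n-1})$ points. Therefore
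\begin{equation}\label{eq:first}
\big|P^{-n}\Sigma\big|^{2^M}\ll P^{-n}\sum_{|\x|\le C_0P}\Phi(\bG_2(\x))+L^{-1}.
\end{equation}

For fixed $\bh$, the sum over $\bc$ factors into sums over the coefficients of the separate $g_i$. Let $S_i(\bh)$ be the sum of $\prod_\omega\phi_i(g_i(\bt_\omega))$ over the permitted coefficients of $g_i$, divided by the product of the $P^{d_\iota}$ with $\iota=(i,\beta)\in I_2$. Each $S_i(\bh)$ is $O(1)$, so
\begin{equation}\label{eq:mass}
P^{-D_2}\sum_\bc\Phi(\bc)=\E_\bh\prod_{i=0}^RS_i(\bh)\ll\min_{0\le i\le R}\E_\bh|S_i(\bh)|.
\end{equation}

\subsubsection{Averaging over the coefficients}
Put $e=2^M-1$. We shall prove that
\begin{equation}\label{eq:Si}
\big(\E_\bh|S_i(\bh)|\big)^{2^e}\ll L^{-1}+L^{O(1)}\|\phi_i\|_{s,P^{d_i}}\qquad(0\le i\le R).
\end{equation}
Write $N=P^{d_i}$ and $h_j=h_j^1-h_j^0$. The $h_j$ are independent, and each takes any given value with probability at most $1/H$.

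If $i=0$, then $S_0(\bh)=T_{\phi_0}(\ba)$ with $a_j=h_jF_0(V\theta_j)$. The distribution $\nu$ of $\ba$ has $\|\nu\|_2\le H^{-M/2}$. Thus \eqref{eq:Si} follows from \eqref{eq:T}, because $M+1\le s$.

Now let $i\ge1$. Fix $\bh$ and all the coefficients of $g_i$ other than its constant term $c$ and its two linear coefficients $\mathbf b$. The factor indexed by $\omega$ is then a function of $c+\mathbf b\cdot\bt_\omega$. It is invariant when $(c,\mathbf b)$ is translated by an element of
\[
U_\omega=\{(-\bu\cdot\bt_\omega,\bu):\bu\in\{1,\dots,Q\}^2\},\qquad Q=\lfloor P^{d_i-1}/L\rfloor\ge H.
\]
We apply Lemma~\ref{lem:CS} in $\Z^3$ to remove the $e$ factors with $\omega\ne\mathbf 0$. For $\Psi$ we take the remaining factor, restricted to $|\mathbf b|\le C_2P^{d_i-1}$. Shifting this restriction costs $O(L^{-1})$, as before. The resulting bound does not depend on the coefficients that were fixed, so Jensen's inequality gives
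\begin{equation}\label{eq:second}
\big(\E_\bh|S_i(\bh)|\big)^{2^e}\ll\E_{\bh,\bu}|T_{\phi_i}(\ba)|+L^{-1}.
\end{equation}
Here the $\bu_\omega^0,\bu_\omega^1$ are independent and uniform in $\{1,\dots,Q\}^2$, and
\[
a_\omega=(\bu_\omega^0-\bu_\omega^1)\cdot\mathbf z_\omega,\qquad
\mathbf z_\omega=\bt_\omega-\bt_{\mathbf 0}=\sum_j\omega_jh_j\theta_j\qquad(\omega\ne\mathbf 0).
\]
It remains to show that $\ba$ is well spread out.

Suppose first that $\omega$ has at least two non-zero entries. As the $\theta_j$ are pairwise non-parallel, $\mathbf z_\omega$ takes any given value with probability at most $H^{-2}$. Among the vectors of size $O(H)$, the number that are integer multiples of an integer vector of size at most $H/L$ is
\[
\ll1+\sum_{0<|\mathbf z|\le H/L}H/|\mathbf z|\ll H^2/L.
\]
We discard the event that $\mathbf z_\omega$ is such a multiple, which has probability $O(L^{-1})$. For any remaining $\bh$, the equation $\bu\cdot\mathbf z_\omega=a$ has at most $1+QL/H$ solutions in $\{1,\dots,Q\}^2$. So $a_\omega$ takes any given value with conditional probability $O(L/(HQ))$.

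If instead $\omega$ is the $j$th unit vector, then $a_\omega=h_jw_j$ with $w_j=(\bu_\omega^0-\bu_\omega^1)\cdot\theta_j$. The $2M$ variables $h_j,w_j$ are independent, and $w_j$ takes any given value with probability at most $1/Q$. We discard the event that some $h_jw_j$ vanishes, which has probability $O(1/H)$. These $M$ products take prescribed non-zero values $a_\omega$ with probability $\ll(HQ)^{-M}\prod\tau(|a_\omega|)$.

The $a_\omega$ are independent once $\bh$ is given. Consequently, the probability $\nu(\ba)$ of obtaining $\ba$ outside the discarded events satisfies
\[
\nu(\ba)\ll\Big(\frac L{HQ}\Big)^e\prod_{\omega\text{ a unit vector}}\tau(|a_\omega|),
\]
and it vanishes unless $|\ba|\ll HQ$. Using $\sum_{a\le y}\tau(a)^2\ll y(\log y)^3$ and $HQ\asymp N/L^2$, we find that $\|\nu\|_2\ll L^{O(1)}N^{-e/2}$. Since $e+1\le s$, the bounds \eqref{eq:T} and \eqref{eq:second} imply \eqref{eq:Si}.

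\subsubsection{The choice of parameters}
Let $B_1$ be the exponent provided by Proposition~\ref{prop:sparse} with $2^MA$ in place of $A$, and take
\[
L=(\log P)^{2^e(B_1+1)+2^MA}.
\]
By assumption, $\|\phi_i\|_{s,P^{d_i}}\le(\log P)^{-B}$ for some $0\le i\le R$. If $B$ is large enough, then \eqref{eq:mass} and \eqref{eq:Si} show that $\sum_\bc\Phi(\bc)\le P^{D_2}(\log P)^{-B_1}$. Proposition~\ref{prop:sparse} and \eqref{eq:first} now give $\Sigma\ll P^n(\log P)^{-A}$. This proves Theorem~\ref{thm:vN}, and with it Theorems~\ref{thm:main} and~\ref{thm:points}.\qed

\begin{thebibliography}{99}

\bibitem{AW} N. Achenjang and K. Woo, \emph{Prime values of linear forms and a quadratic form: one proof and two arithmetic applications}, arXiv:2611.16062.

\bibitem{Birch} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.

\bibitem{Bourgain} J. Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. \textbf{1} (1991), 147--187.

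\bibitem{BP} T. D. Browning and S. Prendiville, \emph{Improvements in Birch's theorem on forms in many variables}, J. reine angew. Math. \textbf{731} (2017), 203--234.

\bibitem{BST} T. D. Browning, E. Sofos and J. Ter\"av\"ainen, \emph{Bateman--Horn, polynomial Chowla and the Hasse principle with probability 1}, arXiv:2212.10373.

\bibitem{CM} B. Cook and \'A. Magyar, \emph{Diophantine equations in the primes}, Invent. Math. \textbf{198} (2014), 701--737.

\bibitem{DLS} K. Destagnol, J. Lyczak and E. Sofos, \emph{Local solubility in generalised Ch\^atelet varieties}, arXiv:2504.11388.

\bibitem{DS} K. Destagnol and E. Sofos, \emph{Rational points and prime values of polynomials in moderately many variables}, Bull. Sci. Math. \textbf{156} (2019); arXiv:1801.03082.

\bibitem{DS2} K. Destagnol and E. Sofos, \emph{Averages of arithmetic functions over polynomials in many variables}, arXiv:2409.18116.

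\bibitem{DW} Y. Diao and L. Wurzinger, \emph{Improved bounds in Birch's theorem for forms in many variables}, arXiv:2609.00757.

\bibitem{DY} Y. Diao and S. Yamagishi, \emph{Prime points on smooth hypersurfaces}, arXiv:2610.09735.

\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Opera de cribro}, Amer. Math. Soc. Colloq. Publ. \textbf{57}, 2010.

\bibitem{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. \textbf{171} (2010), 1753--1850.

\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. \textbf{176} (2012), 1231--1372.

\bibitem{Harari} D. Harari, \emph{M\'ethode des fibrations et obstruction de Manin}, Duke Math. J. \textbf{75} (1994), 221--260.

\bibitem{HSW} Y. Harpaz, A. N. Skorobogatov and O. Wittenberg, \emph{The Hardy--Littlewood conjecture and rational points}, Compos. Math. \textbf{150} (2014), 2095--2111.

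\bibitem{HMP} J. Harris, B. Mazur and R. Pandharipande, \emph{Hypersurfaces of low degree}, Duke Math. J. \textbf{95} (1998), 125--160.

\bibitem{HB} D. R. Heath-Brown, \emph{The density of rational points on non-singular hypersurfaces}, Proc. Indian Acad. Sci. Math. Sci. \textbf{104} (1994), 13--29.

\bibitem{Leng} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{LSS} J. Leng, A. Sah and M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17995.

\bibitem{MTW} L. Matthiesen, J. Ter\"av\"ainen and M. Wang, \emph{Quantitative asymptotics for polynomial patterns in the primes}, arXiv:2405.12190.

\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \emph{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions}, arXiv:2107.02158.

\bibitem{TZ} T. Tao and T. Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. (2016), Paper No. 13.

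\end{thebibliography}
\end{document}
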